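# Infinite generation in the unstable homotopy groups of concordance spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N$ be a compact oriented manifold of dimension at least three whose fundamental group has an element of infinite order. We prove that infinitely many homotopy groups of the smooth concordance space of $N$ have infinite rank, and that the same holds for the kernels of stabilization. The classes are detected by configuration space integrals over planar directed graphs.

**Contents.** 1. Introduction · 2. Preliminaries · 3. The planar graph invariants · 4. The surgery formula · 5. Concordance spaces

## 1 Introduction

Let $N$ be a compact smooth $n$-manifold. Its *concordance space* is the topological group
$$C(N):=\mathrm{Diff}\big(N\times[0,1]\ \text{rel}\ N\times\{0\}\cup\partial N\times[0,1]\big).$$
Crossing with intervals defines a *stabilization map*
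$$C(N)\longrightarrow \mathcal C(N):=\operatorname{hocolim}_r\, C(N\times[0,1]^r).$$
Its target is determined by the algebraic K-theory of $N$ [Wal, WJR], and Igusa [Igu] proved that the map is roughly $n/3$-connected. For a torus, for example, the rational homotopy groups of the target are finite-dimensional [FH].

Much less is known outside the stable range. Budney–Gabai [BG1] and Watanabe [Wat3] discovered homotopy groups of infinite rank for the diffeomorphisms of a solid torus. Every manifold with an element of infinite order in its fundamental group contains an essential solid torus. This raises the question of whether unstable infinite generation occurs for all such manifolds. We show that it does, with no assumption on the homology or the geometry of $N$.

**Theorem A** (see Theorem 5.4). *Let $N$ be a compact connected oriented manifold of dimension $n\ge3$, let $\gamma\in\pi_1(N)$ have infinite order, and let $k\ge1$. Assume that*

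$(*)$ *$k$ is odd, or $n$ is even, or $\gamma$ is not conjugate to $\gamma^{-1}$.*

*Then $\pi_{k(n-2)-1}\,C(N)$ contains a free abelian subgroup of infinite rank that maps to zero in $\pi_{k(n-2)-1}\,\mathcal C(N)$.*

*Remark.* Our families are the identity on both ends of $N\times[0,1]$, so $\pi_{k(n-2)-1}\mathrm{Diff}_\partial(N\times[0,1])$ has infinite rank as well. The method also gives lower bounds for lens spaces, see Remark 5.5.

Condition $(*)$ always holds for $k=1$. This bounds the stable range from above.

**Corollary B.** *If $N$ is as in Theorem A, then $\pi_{n-3}\,C(N)\to\pi_{n-3}\,\mathcal C(N)$ has a kernel of infinite rank. This applies in particular to every closed oriented aspherical manifold of dimension $n\ge3$.*

An infinite fundamental group of a compact oriented 3-manifold is torsion-free or a non-trivial free product, so it has an element of infinite order. Moreover, an element of infinite order in first homology is not conjugate to its inverse. Hence we obtain the following.

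**Corollary C.** *Let $N$ be a compact connected oriented 3-manifold with infinite fundamental group. Then $\pi_j\,C(N)$ contains a free abelian group of infinite rank for every even $j\geq 0$. If $b_1(N)>0$, this holds for every $j\geq 0$.*

**Sketch of the proof of Theorem A.** Kontsevich [Kon] constructs characteristic classes by attaching a form, the propagator, to each edge of a trivalent graph and integrating over the positions of the vertices. On a general manifold, homology obstructs the existence of a propagator. On $N\times\mathbb R$ a propagator always exists, even on the universal cover, and near the two ends it can be made to vanish unless its second argument lies above its first. Such a propagator is not symmetric, so the graphs have to be directed.

We use planar graphs with numbered faces. The numbering directs the edges so that no vertex is a source or a sink. The highest and the lowest vertex then cannot escape to the ends, so the integrands have compact support. We also twist the edges by powers of $\gamma$ so that every cycle has non-trivial holonomy. This makes the relevant diagonals transverse, so there are no hidden faces and no framing is needed.

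**Theorem D** (see Theorem 3.9). *Let $N$ be closed. Each sequence of integers $b=(1=b_1<\dots<b_{k+1})$ determines a homomorphism $I_b\colon\Omega^{SO}_{k(n-2)}(BC(N))\to\mathbb R$.*

We evaluate $I_b$ on families obtained by Borromean surgery along a necklace-shaped graph. Here the directions disappear from the answer, which becomes a signed count of planar embeddings of an undirected graph. At most two embeddings contribute.

**Related work and further research.** Unstable classes for discs were found by Watanabe [Wat1, Wat2] and Krannich–Randal-Williams [KR]. For solid tori, the results of [BG1, Wat3] were extended by Bustamante–Randal-Williams [BR] and by Fernandes–Muñoz-Echániz [FM]. The latter also determine the rational stable range for spin manifolds with infinite cyclic fundamental group. Goodwillie–Krannich–Kupers [GKK] compare stabilization maps of different manifolds in degrees up to about $n$. Budney–Gabai [BG2] proved infinite generation for the diffeomorphism groups of hyperbolic manifolds.

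In dimension three, path components were studied by Ohta–Watanabe [OW] for spherical manifolds and by Lin–Xie–Zhang [LXZ] for infinite fundamental groups. The case $j=0$ of Corollary C is due to the latter. Graphs of higher loop order were used by Yoshioka [Yos] and Irikura [Iri] for long knots of codimension two, which are closely related to solid tori. We know of no earlier result of this kind for general $N$ in infinitely many degrees.

Several of our tools are borrowed. The sum over ribbon graphs is Kontsevich's cycle [Kon, CV]. One-sided propagators are modeled on the Morse-theoretic ones of Fukaya [Fuk]. The surgeries are a version of Watanabe's [Wat2], which were related to concordances by Botvinnik–Watanabe [BW]. The localization argument follows Kuperberg–Thurston [KT] and Lescop [Les].

We do not claim that the degree in Corollary B is the lowest possible. We also leave open the case where $(*)$ fails, in which our invariants vanish on our families.

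**Structure of this paper.** Section 2 sets up notation. Section 3 constructs the invariants. Section 4 computes them on surgery families. Section 5 chooses the families and proves Theorem A.

## 2 Preliminaries

### 2.1 Concordance bundles

**Convention 2.1.** Manifolds are smooth, and (co)homology has real coefficients unless stated otherwise. Until the proof of Theorem 5.4, $N$ is closed, connected, oriented, and of dimension $n\ge3$. We set
$$d:=n+1,\qquad \pi:=\pi_1(N),\qquad M:=N\times\mathbb R,\qquad \tilde M:=\tilde N\times\mathbb R .$$
We fix $k\ge1$ and an element $\gamma\in\pi$ of infinite order, and write $\pi^\gamma$ for its centralizer.

Up to homotopy, $C(N)$ is the group of diffeomorphisms of $M$ that are the identity on $N\times(-\infty,0]$ and have the form $f\times\mathrm{id}$ on $N\times[1,\infty)$. A *concordance bundle* is a smooth bundle $E\to B$ with fiber $M$ and this structure group, where $B$ is a compact oriented manifold.

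The $\mathbb R$-coordinate is well defined on $E$ wherever it is $\le0$ or $\ge1$. We extend it continuously, with values in $[0,1]$, to a *height function* $t\colon E\to\mathbb R$. Each element of the structure group has a unique lift to $\tilde M$ that is the identity on the lower end, and this lift commutes with $\pi$. So there is a fiberwise universal cover $\tilde E\to E$ with deck group $\pi$.

### 2.2 Blow-ups

For a bundle $F\to B$ with oriented $d$-dimensional fibers, $\mathrm{Bl}(F)$ denotes the spherical blow-up of $F\times_BF$ along the diagonal. Over each point of the diagonal lies an oriented $n$-sphere. The integral of a closed $n$-form over these spheres is locally constant, and we call it the *residue*.

**Lemma 2.2.** *Let $\omega$ be a closed $n$-form of residue $1$ on $\mathrm{Bl}(\tilde M)$. Let $a$ and $a'$ be disjoint compact cycles whose dimensions add up to $n$, and suppose $a=\partial\Sigma$. Then $\int_{a\times a'}\omega$ is the intersection number of $\Sigma$ and $a'$, up to a sign depending only on the dimensions. The integral is unchanged if $\omega$ is replaced by $(-1)^d\tau^*\omega$, where $\tau$ swaps the two points.*

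*Proof.* Apply Stokes' theorem to the blow-up of $\Sigma\times a'$. For the last claim, $\tau$ acts antipodally on the spheres, so $(-1)^d\tau^*\omega$ also has residue $1$. ∎

We will use that forms vanishing near a closed subset compute relative cohomology, and that germs of forms along the subset compute its cohomology. The same holds with compact or proper supports.

### 2.3 Oriented graphs

Graphs may have loops and parallel edges. We use Kontsevich's orientation conventions [Kon, CV].

**Definition 2.3.** Let $\Gamma$ have vertex set $V$ and edge set $\mathsf E$. An *orientation* of $\Gamma$ is a generator of
$$\det\mathbb Z^{\mathsf E}\quad(d\text{ even}),\qquad\qquad \det\mathbb Z^{V}\otimes\bigotimes_{e\in\mathsf E}\mathrm{or}(e)\quad(d\text{ odd}).$$
Here $\mathrm{or}(e)\cong\mathbb Z$ has the two directions of $e$ as its generators.

Contracting a non-loop edge $e$ induces an orientation of $\Gamma/e$. For $d$ even, put $e$ first and delete it. For $d$ odd, direct $e$ from the first vertex to the second, and put the merged vertex first.

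### 2.4 H-spaces

Rational framed bordism agrees with rational homology. A homomorphism $\Omega^{SO}_j(Y)\to\mathbb R$ therefore induces a linear form on $H_j(Y;\mathbb Q)$, and the two agree on maps from stably parallelizable manifolds.

**Lemma 2.4.** *Let $Y$ be a path-connected homotopy associative H-space, and let $y\in H_j(Y;\mathbb Q)$ with $j>0$. Write $\mu_r$ for the $r$-fold product and $\bar\Delta_r$ for the $r$-fold reduced coproduct. Then*
$$y+\sum_{r\ge2}\frac{(-1)^{r-1}}{r}\,\mu_r\bar\Delta_r(y)$$
*lies in the image of $\pi_j(Y)\otimes\mathbb Q$.*

*Proof.* This is the first Eulerian idempotent applied to $y$. In a connected cocommutative graded Hopf algebra its image consists of primitives [Pat]. The primitives are the image of the rational Hurewicz map [MM, Appendix]. ∎

## 3 The planar graph invariants

In this section we prove Theorem D.

### 3.1 Planar graphs

**Definition 3.1.** A *planar graph* is a connected graph in the oriented 2-sphere, with all valences at least three and with $k+2$ faces numbered $1,\dots,k+2$. We consider planar graphs up to homeomorphisms of the sphere that preserve the orientation and the numbering. We write $\mathcal P$ for the finite set of trivalent planar graphs. They have $2k$ vertices and $3k$ edges.

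A planar graph has no non-trivial automorphisms, because an orientation-preserving homeomorphism of the sphere of finite order with three fixed points is trivial. Let $c_i$ be the boundary cycle of the $i$-th face. Then $\sum_i c_i=0$, and $c_1,\dots,c_{k+1}$ is a basis of $H_1(\Gamma;\mathbb Z)$.

**Definition 3.2.** We direct the edges of a planar graph as follows.

- An edge between two different faces is directed so that the face with the larger number lies on its left.
- An edge with the same face on both sides is a bridge. Removing it leaves two components, and every other face belongs to exactly one of them. We direct the edge towards the component that carries the smallest of the other face numbers.

We write $e_-$ and $e_+$ for the initial and terminal vertex of $e$. Contracting an edge does not change the directions of the remaining edges.

**Lemma 3.3.** *Every vertex of a graph in $\mathcal P$ has an incoming and an outgoing half-edge.*

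*Proof.* If three different faces meet at the vertex, their numbers cannot increase all the way around it in either direction.

If two different faces meet there, one of them occupies a single corner. The two half-edges bounding that corner are directed coherently along the boundary of that face, so one is incoming and the other is outgoing.

If only one face meets the vertex, all three edges are bridges. The edge leading to the branch with the smallest other face number is outgoing, and the other two are incoming. ∎

A planar graph with one four-valent vertex and all other vertices trivalent arises from exactly two pairs $(\Gamma,e)$ with $\Gamma\in\mathcal P$ by contracting $e$. We call these pairs its *resolutions*.

**Lemma 3.4.** *The graphs in $\mathcal P$ can be oriented so that:*

1. *the two resolutions of a graph induce opposite orientations on it;*
2. *passing to the mirror image, with the same face numbers, multiplies the orientation of the underlying graph by $1$ if $d$ is odd and by $(-1)^{k+1}$ if $d$ is even.*

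*Proof.* First let $d$ be odd. Choose any order of the vertices and any directions of the edges. List the half-edges in two ways: edge by edge, with the initial half first, and vertex by vertex, in counterclockwise order. Declare the choice positive if the two lists differ by an even permutation. Swapping two vertices or reversing an edge changes the parity, so this defines an orientation.

Suppose $e$ runs from the first vertex to the second, with halves $h$ and $h'$. The second list can be taken to begin with $h_1,h_2,h,h',h_3,h_4$. Deleting $h,h'$ from both lists preserves the parity. So the orientation of $\Gamma/e$ is described by a list beginning with $h_1,h_2,h_3,h_4$. The other resolution gives $h_2,h_3,h_4,h_1$, which differs by an odd permutation. This proves (1). Mirroring reverses $2k$ cyclic orders, which proves (2).

Now let $d$ be even. A choice of directions gives an exact sequence
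$$0\to H_1(\Gamma;\mathbb Z)\to\mathbb Z^{\mathsf E}\to\mathbb Z^V\to\mathbb Z\to0 .$$
It identifies an orientation for even $d$ with the tensor product of an orientation for odd $d$ and a generator of $\det H_1(\Gamma;\mathbb Z)$. Contracting $e$ divides out the acyclic subcomplex spanned by $e$ and its boundary. Hence the identification commutes with contraction up to a sign depending only on $k$. We take the orientation constructed above and the generator $c_1\wedge\dots\wedge c_{k+1}$. The latter is preserved by contraction and is multiplied by $(-1)^{k+1}$ under mirroring. ∎

**Definition 3.5.** A *weight* is a sequence of integers $b=(1=b_1<\dots<b_{k+1})$. We set $b_{k+2}:=-(b_1+\dots+b_{k+1})$. For each planar graph we choose an integral 1-cochain $z$ with $z(c_i)=b_i$ for all $i$, and we set $g_e:=\gamma^{z(e)}$.

The cochain $z$ is unique up to a coboundary, and it maps $H_1(\Gamma;\mathbb Z)$ onto $\mathbb Z$. Its value on an embedded cycle is, up to sign, the sum of a non-empty proper subset of the $b_i$. Such a sum is never zero.

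### 3.2 Propagators

Let $E\to B$ be a concordance bundle. Let $A\subset\mathrm{Bl}(\tilde E)$ be the closure of the set of pairs of distinct points $(x,y)$ satisfying
$$t(y)\le t(x)\qquad\text{and}\qquad\big(t(x)\ge2\ \text{ or }\ t(y)\le-1\big).\tag{1}$$

**Definition 3.6.** A form on $\mathrm{Bl}(\tilde E)$ is *admissible* if it is invariant under the diagonal action of $\pi$, vanishes near $A$, and has support in $\mathrm{Bl}(\tilde E)/\pi$ that is proper over $E\times_BE$. A *propagator* is a closed admissible $n$-form of residue $1$.

**Proposition 3.7.** *Propagators exist, and every propagator over $\partial B$ extends to one over $B$.*

*Proof.* Let $A'\subset E\times_BE$ be defined by (1). The pair $(E\times_BE,A')$ is a bundle of pairs with fiber $N\times N\times(\mathbb R^2,A_0)$. The set $A_0$ is the union of two intersecting convex sets, so it is contractible. Hence the pair is acyclic for every local coefficient system.

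Consider the blow-down map from $\mathrm{Bl}(\tilde E)/\pi$ to the covering space $(\tilde E\times_B\tilde E)/\pi$ of $E\times_BE$. It is a bijection off the diagonal, which is a copy of $E$. The fiber over a point of the diagonal is an $n$-sphere. This sphere meets $A$ in a closed hemisphere if the point lies over $A'$, and misses $A$ otherwise. The Leray spectral sequence therefore gives an exact sequence
$$H^q(E\times_BE,A';\mathbb R[\pi])\to H^q_{\mathrm{adm}}\to H^{q-n}(E)\to H^{q+1}(E\times_BE,A';\mathbb R[\pi]),$$
where $H_{\mathrm{adm}}$ is the cohomology of admissible forms and the middle map is integration over the spheres. Thus the residue is an isomorphism $H^n_{\mathrm{adm}}\cong H^0(E)$.

This proves existence, and it shows that two propagators differ by the differential of an admissible form. To extend a propagator from $\partial B$, compare it with the restriction of any propagator over $B$, and extend a primitive of the difference using a collar and a cutoff function. ∎

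### 3.3 The integrals

Fix a weight $b$ and a propagator $\omega$. For a planar graph $\Gamma$, let $\tilde E^V$ be the fiber power over $B$ indexed by its vertices. For each edge set
$$\Delta_e:=\{x\in\tilde E^V : x_{e_-}=g_e\,x_{e_+}\}.$$
The edges $e$ for which $\Delta_e$ contains a given point form a forest, since a cycle among them would give a non-trivial power of $\gamma$ with a fixed point. In particular $\Delta_e$ is empty for a loop, and the submanifolds $\Delta_e$ are mutually transverse.

Blowing up all the $\Delta_e$ therefore gives a manifold with corners. Apart from the part over $\partial B$, it has one boundary hypersurface for each non-loop edge. Let $X_\Gamma$ be its quotient by the diagonal action of $\pi^\gamma$. It carries the smooth closed form
$$\Omega_\Gamma:=\bigwedge_{e}\omega(x_{e_-},\,g_e\,x_{e_+}).$$
An orientation of $\Gamma$ fixes the sign of $\int_{X_\Gamma}\Omega_\Gamma$. For $d$ even it orders the factors of $\Omega_\Gamma$. For $d$ odd, together with the directions of Definition 3.2, it orders the factors of $\tilde E^V$. Changing $z$ by a coboundary translates the $x_v$ by powers of $\gamma$ and does not change the integral.

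**Lemma 3.8.** *For $\Gamma\in\mathcal P$, the form $\Omega_\Gamma$ has compact support.*

*Proof.* Consider an interior point at which $\Omega_\Gamma\neq0$. A highest vertex has an outgoing edge by Lemma 3.3. If its height were at least $2$, the factor of that edge would vanish by (1). In the same way, a lowest vertex has an incoming edge and so has height greater than $-1$. Thus the support lies over a compact subset of $E^V$.

Write $x_v=a_vy_v$, with $a_v\in\pi$ and with $y_v$ in a fixed compact subset of $\tilde E$. Since $\omega$ has proper support, the elements $a_{e_-}^{-1}g_ea_{e_+}$ lie in a fixed finite set. They determine $(a_v)_v$ up to the diagonal action of $\pi^\gamma$, because $\Gamma$ is connected and its holonomy group is $\langle\gamma\rangle$. So only finitely many orbits of families $(a_v)_v$ occur. ∎

The form $\Omega_\Gamma$ has degree $3kn=2kd+k(n-2)$. If $B$ is closed of dimension $k(n-2)$, we set
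$$I_b(E):=\sum_{\Gamma\in\mathcal P}\int_{X_\Gamma}\Omega_\Gamma .$$

**Theorem 3.9.** *The number $I_b(E)$ does not depend on the propagator. It defines a homomorphism $\Omega^{SO}_{k(n-2)}(BC(N))\to\mathbb R$.*

*Proof.* Let $B$ have dimension $k(n-2)+1$, and let $\omega$ be a propagator over $B$. We claim that $I_b(E|_{\partial B})=0$.

By Lemma 3.8 and Stokes' theorem, this number is, up to sign, the sum of the integrals over the hypersurfaces indexed by pairs $(\Gamma,e)$ with $e$ not a loop. For such a pair we may assume $z(e)=0$. The hypersurface is then an $n$-sphere bundle over $X_{\Gamma/e}$. The factor of $e$ has integral $1$ over the spheres, and the other factors are pulled back from $X_{\Gamma/e}$. So the pair contributes $\int_{X_{\Gamma/e}}\Omega_{\Gamma/e}$, taken with the induced orientation and multiplied by a sign depending only on $d$ and $k$. These contributions cancel in pairs by Lemma 3.4(1), which proves the claim.

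By Proposition 3.7, the claim applied to cylinders gives independence of the propagator. Applied to general $B$, it gives bordism invariance. ∎

## 4 The surgery formula

In this section we compute $I_b$ on families built by Borromean surgery.

### 4.1 Blocks

**Construction 4.1.** Let $q\in\{1,d-2\}$ and $K:=S^{q-1}$, with base point $*$. In $D^d$ take three disjoint, simultaneously boundary-parallel discs of dimensions $d-2$, $d-1-q$ and $1$. Let $R\simeq S^1\vee S^q$ be the complement of open tubular neighborhoods of the first two.

Choose arcs $a_s$ in $R$, for $s\in K$, that agree near their ends and such that $a_*$ is the third disc. We require the swept-out map $S^q\to R$ to be the Whitehead product of the two inclusions. For $q=1$ this is their commutator. Since $(q-1)+2<d$, the arcs may be taken to be embedded.

A normal framing of $a_*$ extends to the family, constantly near the ends. Indeed, the obstruction lies in the stable group $\pi_{q-1}SO(d-1)$ and vanishes because $R$ is parallelizable.

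Removing tubular neighborhoods of the arcs gives a bundle $\hat P\to K$ with trivialized boundary. We call its fiber $P$ over $*$ a *block*, of *type I* if $q=1$ and of *type II* if $q=d-2$. The three meridian spheres, of dimensions $1$, $q$ and $d-2$, are its *leaves*. By Alexander duality they form a basis of the reduced homology of every fiber. The block $P$ is a regular neighborhood of a standard wedge of its leaves. Finally, we define the closed manifold
$$Z_P:=\hat P\cup_{\partial P\times K}\partial P\times D^q .$$

**Lemma 4.2.** *The framing can be chosen so that the following hold.*

1. *There are classes $\alpha,\beta,\delta\in H^*(Z_P)$, dual to the leaves, whose eight square-free monomials form a basis of $H^*(Z_P)$.*
2. *Word length in $\alpha,\beta,\delta$ is a grading of the algebra $H^*(Z_P)$. For type I, we have $\alpha^2=\beta^2=\delta^2=0$.*
3. *Let $c$ be a cycle in $\partial P$ that bounds in some fiber. Then $c$ bounds in every fiber, and $K\times c$ bounds in $\hat P$.*

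*Proof.* The framed arcs define a framed embedding of $\partial([0,1]\times D^q)$ in $\partial(R\times D^q)$. Attaching a $(q+1)$-handle along it gives a manifold $W\simeq S^1\times S^q$ of dimension $d+q$, with $\partial W=Z_P$.

By duality, $H^*(W,\partial W)$ is a free $H^*(W)$-module on one class of degree $d-1$. The map $H^*(W,\partial W)\to H^*(W)$ can be non-zero only for type II, where it is given by the self-intersection number of the generator of $H_{d-1}(W;\mathbb Z)$. This number is zero if $d$ is even.

Suppose $d$ is odd. Since $\pi_{d-2}SO(d-1)\to\pi_{d-2}SO$ is onto, we can reframe the arcs so that $W$ is stably parallelizable. The self-intersection number is then even. Reframing by the clutching function of $TS^{d-1}$ changes it by $2$, so we can make it zero.

It follows that $H^*(Z_P)$ is a free $H^*(W)$-module on $1$ and a class $\delta$ of degree $d-2$. We can take $\delta$ to have value $1$ on the belt sphere of the handle, which is the third leaf. Let $\alpha$ and $\beta$ be the generators of $H^*(W)$. After subtracting a multiple of $\beta$ from $\delta$ if necessary, we obtain (1).

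For type II, we have $\alpha^2=0$, and $\beta^2$ and $\delta^2$ are multiples of $\beta\delta$ for degree reasons. For type I, we have $\alpha^2=\beta^2=0$, and $\delta^2=0$ unless $d=4$. If $d=4$, we achieve $\delta^2=0$ by adding a multiple of $\alpha\beta$ to $\delta$. This proves (2).

The classes $1,\alpha,\beta,\delta$ span the cohomology of each fiber. By Leray–Hirsch they generate $H^*(\hat P)$ over $H^*(K)$. On $\partial P\times K$ they are pulled back from $\partial P$, because they extend over $\partial P\times D^q$. If $c$ bounds in one fiber, all four classes vanish on $c$, and (3) follows. ∎

### 4.2 Surgery data

Let $U\cong S^1\times D^{n-1}$ be a tubular neighborhood of an embedded loop in $N$ that represents $\gamma$, and set $X:=U\times[0,1]\subset M$.

**Definition 4.3.** A *surgery datum* is a finite set of disjointly embedded blocks in the interior of $X$, each with an index in $\{1,\dots,k\}$, subject to the following conditions.

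- Every index occurs on a block of each type.
- Each block lies in the interior of an embedded ball in $X$.
- The balls of the type I blocks are pairwise disjoint, and each contains its block in the standard position of Construction 4.1, up to a collar.

Let $B:=(S^0)^k\times(S^{d-3})^k$, with one factor for each type and index. The two points of $S^0$ have opposite orientations. In $B\times X$, replace each block $P$ by the family $\hat P$, parametrized by the corresponding factor.

A type I replacement does not change the diffeomorphism type of its ball relative to the boundary. The type II parameters range over a connected space. So the result is an $X$-bundle with trivialized boundary, and it extends trivially to a concordance bundle $E\to B$.

A *lift* is a component of the preimage of a block in $\tilde M$. For a lift $P$, let $M_P\to K$ be obtained from $K\times\tilde M$ by replacing only $P$. Removing collars of $\partial P$ over which $\hat P$ is trivial, we fix smaller copies $P''\subset\operatorname{int}P'$ and $P'\subset\operatorname{int}P$. We call $\hat P'$ the *core*. Fix a propagator $\omega_0$ for the bundle $M$ over a point.

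**Proposition 4.4.** *There are closed $n$-forms $\omega^P$ on $\mathrm{Bl}(M_P)$ for every lift $P$, and $\omega^{PQ}$ on $\hat P\times\hat Q$ for every ordered pair of distinct lifts, with the following properties.*

1. *$\omega^P=\omega_0$ where neither point lies in the core of $P$.*
2. *$\omega^{PQ}=\omega^P$ where the second point is outside the core of $Q$, and $\omega^{PQ}=\omega^Q$ where the first point is outside the core of $P$.*
3. *Define $\omega$ at $(x,y)$ to be $\omega^{PQ}$ if $x\in\hat P$ and $y\in\hat Q$ with $P\ne Q$, to be $\omega^P$ if $P$ is the only lift containing $x$ or $y$, and to be $\omega_0$ otherwise. Then $\omega$ is a propagator for $E$.*

*Proof.* The group $\pi$ acts freely on the set of lifts. We make the choices below once for each orbit of lifts, or of pairs of lifts, and extend them equivariantly.

*One lift.* Let $D\subset\tilde M$ be the open ball around $P$, and let $D_P\subset M_P$ be its modification. Choose a smooth map $h\colon M_P\to\tilde M$ that is the projection outside $\hat P''$ and maps $\hat P''$ into $D$. The form $(h\times h)^*\omega_0$ is defined outside a compact subset of $\mathrm{Bl}(D_P)$. The fibers of $\mathrm{Bl}(D_P)\to K$ are $\mathbb R^d\times S^n\times[0,\infty)$, so $H_c^*(\mathrm{Bl}(D_P))=0$. Hence there is a closed form $\omega'$ on $\mathrm{Bl}(M_P)$ that equals $(h\times h)^*\omega_0$ outside a larger compact subset of $\mathrm{Bl}(D_P)$. Its residue is $1$.

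Let $L:=D\setminus\operatorname{int}P'$. Near the preimage of $K\times L\times L$ in $\mathrm{Bl}(D_P)$, the difference $u:=\omega'-\omega_0$ is closed and compactly supported. Since $H^0_c(K\times L)=0$, the Leray sequence of the blow-down shows that its class comes from $H^n_c(K\times L\times L)$. By Alexander duality, $H^*_c(L)$ lies in degrees $1$ and $d-2$ and is detected by compact cycles in $L$. So the class of $u$ vanishes provided that
$$\int_{\kappa\times a\times a'}\omega'=\int_{\kappa\times a\times a'}\omega_0\tag{2}$$
whenever $\kappa$ is a point or all of $K$, the cycles $a,a'$ lie in the interior of $L$, and the dimensions add up to $n$. By general position we may take $a$ and $a'$ to be disjoint.

Choose a chain $\Sigma$ in $D$ with boundary $a$, transverse to $a'$ and to $\partial P'$. By Lemma 4.2(3), there is a chain in $D_P$ over $\kappa$ that agrees with $\kappa\times\Sigma$ outside the core and has the same boundary. By Stokes' theorem, both sides of (2) count the same signed intersection points with $a'$. These lie outside the core, and there are none if $\dim\kappa>0$. This proves (2).

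Thus $u$ is the differential of a compactly supported form near the preimage of $K\times L\times L$. Extending this form by a cutoff and subtracting its differential from $\omega'$ gives $\omega^P$.

*Two lifts.* Property (2) of the proposition prescribes a closed form near the boundary of $\hat P'\times\hat Q'$. The obstruction to extending it lies in $H^d(\hat P'\times\hat Q',\partial)$. Below degree $d-1$, the homology of $(\hat P',\partial)$ is concentrated in degree $2$, where it is spanned by classes in single fibers. So the obstruction vanishes if $d>4$.

If $d=4$, we must show that the prescribed form has integral zero over $\partial(\sigma\times\sigma')$, for relative 2-cycles $\sigma$ and $\sigma'$ in fibers of the two cores. Let $c$ and $c'$ be their boundaries. By Lemma 4.2(3), these bound chains $\sigma_0\subset P'$ and $\sigma_0'\subset Q'$ in the unmodified manifold. Stokes' theorem on $\sigma\times\sigma_0'$ and on $\sigma_0\times\sigma'$ gives
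$$\int_{\sigma\times c'}\omega^P+\int_{c\times\sigma'}\omega^Q=-\int_{c\times\sigma'_0}\omega_0-\int_{\sigma_0\times c'}\omega_0=-\int_{\partial(\sigma_0\times\sigma_0')}\omega_0=0 .$$

*Assembly.* Since $\omega_0$ has proper support, the prescribed form is zero for all but finitely many orbits of pairs. For those pairs we take $\omega^{PQ}=0$. The assembled form $\omega$ is then smooth, closed, invariant, properly supported, and of residue $1$. Near $A$ it equals $\omega_0$ or $(h\times h)^*\omega_0$. Since $h$ only moves points within heights $[0,1]$, it vanishes there. ∎

### 4.3 Evaluation

For distinct lifts $P$ and $Q$, the *linking class* $\lambda(P,Q)\in H^n(Z_P\times Z_Q)$ is the unique linear combination of products of one generator of each factor whose value on a product of leaves $a\times a'$ is $\int_{a\times a'}\omega_0$. By Lemma 2.2, its coefficients are linking numbers up to sign, and
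$$\tau^*\lambda(Q,P)=(-1)^d\,\lambda(P,Q).\tag{3}$$

A *placement* of $\Gamma\in\mathcal P$ assigns a lift $P_v$ to each vertex so that every combination of type and index occurs exactly once. We orient $\prod_vZ_{P_v}$ compatibly with the inclusion $\prod_v\hat P_v\subset\tilde E^V$. We identify $Z_{gP}$ with $Z_P$ by the deck transformation $g$.

**Theorem 4.5.** *For the bundle $E$ of a surgery datum,*
$$I_b(E)=\sum_{\Gamma\in\mathcal P}\ \sum_{(P_v)}\ \int_{\prod_vZ_{P_v}}\ \prod_e\lambda(P_{e_-},\,g_eP_{e_+}),$$
*where $(P_v)$ runs over the placements of $\Gamma$ modulo $\pi^\gamma$.*

*Proof.* We use the propagator of Proposition 4.4. Consider the configurations that miss all cores of a given type and index. There $\Omega_\Gamma$ does not depend on the corresponding factor of $B$. Hence it vanishes for type II, and the two points of $S^0$ cancel for type I. We sort configurations by the first type and index that they miss. Since there are $2k$ vertices and $2k$ factors, only the sets $\prod_v\hat P'_v$ given by placements contribute.

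The lifts $P_{e_-}$ and $g_eP_{e_+}$ are distinct, even if $e$ is a loop, because then $g_e\ne1$. So the factor of $e$ is pulled back from some $\omega^{PQ}$.

Choose a smooth map from the complement of the core in $Z_P$ to the collar $P\setminus P'$ that is the projection near the core. Using these maps, $\omega^{PQ}$ extends from the product of the cores to a closed form on $Z_P\times Z_Q$. Each of these maps either lowers the dimension or has degree zero. The added regions therefore contribute nothing, and the integral over $\prod_v\hat P'_v$ equals the integral over $\prod_vZ_{P_v}$ of the product of the classes $[\omega^{PQ}]$.

The top class of $\prod_vZ_{P_v}$ has word length $6k$. All generators have degree at most $n-1$, so every term of $[\omega^{PQ}]$ has length at least $2$. As there are $3k$ edges, only the terms of length exactly $2$ matter.

The terms with one generator from each factor make up $\lambda(P,Q)$, as one sees by evaluating on leaves placed in the collars. The component in $H^n(Z_P)\otimes H^0(Z_Q)$ is the class of $\omega^P(-,y)$ for a point $y\notin P$. Since $\tilde M\setminus P$ is connected, we can move $y$ to height $-1$, where this form vanishes. The component in $H^0(Z_P)\otimes H^n(Z_Q)$ vanishes in the same way, by moving the first point to height $2$. ∎

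## 5 Concordance spaces

### 5.1 Necklaces

Let $\Lambda$ be the trivalent graph with vertices $u_i$ and $v_i$ for $i\in\mathbb Z/k$, with one edge $e_i$ from $v_i$ to $u_i$ and two edges $e_i',e_i''$ from $u_i$ to $v_{i+1}$. For a weight $b$, define a cochain $z_b$ on $\Lambda$ by
$$z_b(e'_i)=b_i\quad(1\le i\le k),\qquad z_b(e_k)=b_{k+1},$$
and by zero on all other edges.

**Construction 5.1.** Choose disjoint balls in $X$, one for each vertex of $\Lambda$. Join them by disjoint arcs, one for each edge, so that the resulting map $H_1(\Lambda;\mathbb Z)\to H_1(X;\mathbb Z)=\mathbb Z$ is $[z_b]$.

Place a type II block of index $i$ in the ball of $v_i$. By an ambient isotopy, push a finger of its one-dimensional leaf along $e_i$, and push fingers of its two $(d-2)$-dimensional leaves along $e'_{i-1}$ and $e''_{i-1}$. We do this so that the type II blocks meet the ball of $u_i$ exactly in tubular neighborhoods of three standard discs of dimensions $d-2$, $d-2$ and $1$. The rest of that ball, shrunk slightly, is a type I block, to which we give the index $i$. We write $E_b$ for the bundle of this surgery datum.

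The type II blocks still lie in disjoint balls, and so do the type I blocks. Each leaf of a type I block is a meridian of exactly one leaf of a type II block. Hence we can choose a lift $P_w$ for each vertex $w$ of $\Lambda$ with the following property. An edge $e$ from $w$ to $w'$ gives linking number $\pm1$ between a leaf of $P_w$ and a leaf of $\gamma^{z_b(e)}P_{w'}$, and up to the action of $\pi$ there are no other non-zero linking numbers. Every leaf belongs to exactly one edge.

**Proposition 5.2.** *We have $I_{b'}(E_b)=0$ for $b'\ne b$. If $(*)$ holds, then $I_b(E_b)\neq0$.*

*Proof.* Expand the products in Theorem 4.5, with $z$ now the cochain of the weight $b'$. Each monomial of a linking class comes from an edge of $\Lambda$ and contains a generator of a type I block. These generators square to zero, so a non-zero term uses each of the $3k$ edges of $\Lambda$ exactly once. Conversely, every such term is non-zero by Lemma 4.2(1).

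The non-zero terms therefore correspond to graph isomorphisms $f\colon\Gamma\to\Lambda$, together with placements $P_v=a_vP_{f(v)}$ such that
$$a_{e_-}^{-1}\,\gamma^{z(e)}\,a_{e_+}=\gamma^{(f^*z_b)(e)}\qquad\text{for all }e.\tag{4}$$
Multiply these equations along closed paths based at a vertex $v$. Both $[z]$ and $f^*[z_b]$ are surjections onto $\mathbb Z$. So $a_v$ conjugates $\gamma$ to $\gamma^{\varepsilon}$ for some $\varepsilon=\pm1$, and $f^*[z_b]=\varepsilon[z]$. Conversely, given such $f$ and $a_v$, equation (4) determines all the other $a_w$. Thus each such $f$ gives exactly one placement modulo $\pi^\gamma$. The case $\varepsilon=-1$ occurs only if $\gamma$ is conjugate to $\gamma^{-1}$.

Planar graphs have no automorphisms. Hence the pairs $(\Gamma,f)$ are the embeddings of $\Lambda$ in the oriented sphere with numbered faces, and we must count those for which $z_b$ takes the value $\varepsilon b_i'$ on the $i$-th face.

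In any embedding, each pair $e_i',e_i''$ bounds a face, because the rest of $\Lambda$ is connected. So there are $2^k$ embeddings, indexed by signs $s_1,\dots,s_k$. The values of $z_b$ on their faces are
$$s_1b_1,\ \dots,\ s_kb_k,\qquad b_{k+1}+\sum_{s_i=-1}b_i,\qquad -b_{k+1}-\sum_{s_i=+1}b_i .$$
For $\varepsilon=1$ exactly one of these numbers must be negative, and for $\varepsilon=-1$ exactly one must be positive. In both cases this forces $s_i=\varepsilon$ for all $i$, and then $b'=b$. The numbering of the faces is determined, since the $b_i$ are distinct.

So there are no terms if $b'\ne b$. If $b'=b$ and $\gamma$ is not conjugate to its inverse, there is exactly one term. Otherwise there are two terms, whose planar graphs are mirror images. By (3), a term depends on $\Gamma$ only through the orientation that $f$ induces on the undirected graph $\Lambda$. By Lemma 3.4(2), the two terms are equal if $d$ is odd or $k$ is odd. ∎

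Placing copies of $X$ on top of each other makes $Y:=B\mathrm{Diff}_\partial(X)$ a path-connected homotopy associative H-space. We pull the invariants back along the map $Y\to BC(N)$.

**Proposition 5.3.** *For each weight $b$ there is a class $x_b\in\pi_{k(n-2)}(Y)\otimes\mathbb Q$ with $I_{b'}(x_b)=I_{b'}(E_b)$ for all weights $b'$.*

*Proof.* Let $y\in H_{k(n-2)}(Y;\mathbb Q)$ be the class of the surgery family, and let $x_b$ be the homotopy class provided by Lemma 2.4. It suffices to show that $I_{b'}$ vanishes on $\mu_r\bar\Delta_r(y)$ for $r\ge2$.

Apply the reduced coproduct to the fundamental class of $(S^{d-3})^k$, over each point of $(S^0)^k$. This writes $\mu_r\bar\Delta_r(y)$ as a signed sum over the ordered partitions of $\{1,\dots,k\}$ into non-empty sets $J_1,\dots,J_r$. Each summand is the class of a surgery datum in $r$ stacked copies of $X$. The $j$-th copy contains all the type I blocks of Construction 5.1 and the type II blocks with index in $J_j$.

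A placement for this datum uses every type II block, so it meets at least two of the copies. As $\Gamma$ is connected, some edge joins blocks in different copies. Its linking class is zero, because each leaf bounds within its own copy. The summand therefore has invariant zero by Theorem 4.5. ∎

### 5.2 The main theorem

**Theorem 5.4.** *Let $N$ be a compact connected oriented manifold of dimension $n\ge3$, let $\gamma\in\pi_1(N)$ have infinite order, and let $k\geq1$ satisfy $(*)$. Set $j:=k(n-2)-1$. Then the image of $\pi_j\mathrm{Diff}_\partial(X)\to\pi_j\,C(N)$ contains a free abelian group of infinite rank that maps to zero in $\pi_j\,\mathcal C(N)$.*

*Proof.* First let $N$ be closed. Choose non-zero multiples of the $x_b$ that lie in the abelian group $\pi_{j+1}(Y)=\pi_j\mathrm{Diff}_\partial(X)$. By Theorem 3.9, each $I_{b'}$ defines a homomorphism on $\pi_{j+1}BC(N)$. By Propositions 5.2 and 5.3, the matrix $I_{b'}(x_b)$ is diagonal with non-zero diagonal entries. There are infinitely many weights. So the chosen elements generate a free abelian group $F$ of infinite rank that injects into $\pi_j\,C(N)$.

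If $N$ has boundary, extend concordances by the identity to the double of $N$. The double retracts onto $N$, so $\gamma$ still has infinite order there and $(*)$ still holds. The group $F$ injects into $\pi_j$ of the concordance space of the double, and hence into $\pi_j\,C(N)$.

The map $F\to\pi_j\,\mathcal C(N)$ factors through $\pi_j\,\mathcal C(U)$. Since $U\simeq S^1$, the vector space $\pi_j\,\mathcal C(U)\otimes\mathbb Q$ is a quotient of
$$K_{j+2}(\mathbb Z[t^{\pm1}])\otimes\mathbb Q\cong\big(K_{j+2}(\mathbb Z)\oplus K_{j+1}(\mathbb Z)\big)\otimes\mathbb Q$$
by [Wal, WJR]. This space is finite-dimensional. Hence the kernel of $F\to\pi_j\,\mathcal C(U)$ has infinite rank, and it is the required subgroup. ∎

**Remark 5.5.** Suppose instead that $N$ is closed and that $\gamma$ is central of finite order $m$. Restrict to the weights with $2(b_1+\dots+b_{k+1})<m$. Embedded cycles then still have non-trivial holonomy, so Sections 3 and 4 apply unchanged. In Proposition 5.2 only $\varepsilon=1$ occurs, and the face values lie in $(-m/2,m/2)$, so congruence modulo $m$ implies equality. Thus the rank of $\pi_{k(n-2)-1}\,C(N)$ is at least the number of such weights, which grows like a positive multiple of $m^k$. In particular, for each $j\ge0$, the rank of $\pi_j\,C(L)$ tends to infinity with the order of the fundamental group of the three-dimensional lens space $L$.
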